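# Counting factors in high-dimensional time series: The exact threshold under an unknown noise distribution

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper determines when the number of factors of a high-dimensional time series can be estimated if neither the covariance matrix nor the distribution of the white noise is known. Let the ratio of the dimension to the sample size converge to $c<1$, and let $\theta$ be the smallest nonzero eigenvalue of a sum of squared standardized autocovariance matrices. For independent and identically distributed noise vectors, subject to a fourth moment condition and a small-ball condition, the minimax threshold for $\theta$ is $c/(1-c)$ if $c\le1/3$, and $4/\{27(1-c)^3\}$ if $c>1/3$. Above the threshold a polynomial-time estimator is consistent. Below it no procedure can reliably distinguish one factor from none. The threshold for Gaussian noise is $c/(1-c)$ throughout, so Gaussian noise is least favorable exactly when $c\le1/3$. For exchangeable white noise the threshold is $c/(1-c)^3$. A single estimator attains all three thresholds.

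## 1. Introduction

Large panels of time series are usually modeled through a few latent processes, and the first task is to decide how many are needed. In the model of [20, 14, 13], a $p$-variate series is the sum of a component driven by $r$ factors and a white noise. The model is attractive because $r$ is identified by serial dependence alone. The components of the noise may depend on each other in any way.

In this paper we ask how much serial dependence is needed to determine $r$ at this level of generality, when $p$ is comparable to the sample size $n$.

Lam and Yao [13] proposed an estimator based on ratios of eigenvalues, and obtained rates for those ratios which improve with the strength of the factors. Later refinements include [7, 22]. Li, Wang and Yao [15] found the phase transition for the singular values of the lag-one sample autocovariance matrix, for noise with independent components of equal variance. Tieplova and Loubaton [23] allowed an unknown covariance matrix for complex Gaussian noise in a related state-space model. They showed that canonical correlations determine the order for sufficiently strong signals, in a regime where $p<n/2$. These works describe when particular statistics succeed. They do not say when every method must fail, and their sharp constants depend on the form of the noise.

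Our contributions are the following:

(i) the exact minimax threshold for estimating $r$ over a nonparametric class of noise distributions, which changes its form at $p/n=1/3$;

(ii) an affine invariant, polynomial-time estimator which attains this threshold for all $c=\lim p/n<1$, with no knowledge of the noise or of the factor dynamics;

(iii) the exact threshold for exchangeable white noise, which quantifies the value of serial independence.

Exact detection thresholds are known for several Gaussian spiked models; see [19, 11, 5]. For spiked Wigner matrices with independent entries, Gaussian noise is the hardest case [21]. Here a mixture of two Gaussian distributions is strictly harder as soon as $c>1/3$. The approximate factor models of econometrics, as in [2], address a different question, since they identify the factors by restricting the noise covariance.

Several of our tools have precedents. Standardized autocovariances go back to [4]. Our statistics are analogues of the cycle counts and nonbacktracking traces used for random graphs [17, 3], and holding out a small part of the data at a sharp threshold appears in [10]. Lemma 1 is related to asymptotic freeness over the diagonal [1]. Our weights solve a regularized $D$-optimal design problem [12] on the residual space. Weights of a similar form, built from known leverage scores, are used in [18] to remove the bias of sketched inverses. The random perturbation of the weights is borrowed from differential privacy [6]. The lower bound combines reduction by the triangular group, as in [8], with a truncated second moment, as in [21].

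Section 2 presents the model and the estimator. Section 3 gives the consistency results, and Section 4 the matching lower bounds. The proofs are collected in the Appendix.

## 2. Models and estimation

### 2.1. Models

We observe

$$y_t=Ax_t+\varepsilon_t,\qquad t=1,\dots,n,\tag{2.1}$$

where $A$ is a constant $p\times r$ matrix and $r\ge0$. Everything in (2.1) may depend on $n$. Put $\Sigma_y=\operatorname{Var}(y_t)$, $\Sigma_y(k)=\operatorname{Cov}(y_{t+k},y_t)$ and $\Sigma_x(k)=\operatorname{Cov}(x_{t+k},x_t)$.

**(C1)** The vectors $\varepsilon_1,\dots,\varepsilon_n$ are exchangeable and mutually uncorrelated. They are independent of $\{x_t\}$, which is weakly stationary with mean zero. The matrix $\Sigma_y$ is nonsingular, and $A'\Sigma_y^{-1}A=I_r$.

The last equation is only a normalization. Let

$$\tilde y_t=\Sigma_y^{-1/2}(y_t-Ey_t),\qquad \eta_t=A'\Sigma_y^{-1}(\varepsilon_t-E\varepsilon_t).$$

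After an orthogonal transformation, $\tilde y_t$ consists of $x_t+\eta_t$ and a $(p-r)$-vector $z_t^\circ$ which is a function of $\varepsilon_t$ alone. Write $z_t=(1,z_t^{\circ\prime})'$. Then

$$\Sigma_x(0)+\operatorname{Var}(\eta_t)=I_r,\qquad Ez_tz_t'=I,\qquad Ez_t\eta_t'=0.\tag{2.2}$$

The next condition is a law of large numbers in $r$ dimensions. The constant $\kappa\geq1$ does not depend on $n$.

**(C2)** We have $r\le\kappa$, $\Sigma_x(0)\succeq\kappa^{-1}I_r$ and $E\|x_t\|^4\le\kappa$. The averages of $x_t$ and of $x_{t+k}x_t'$ over any $s$ consecutive times differ from their expectations by at most $\kappa(1+|k|)s^{-1/\kappa}$ in mean norm. For $n^{-1}\sum_{t\le n}\eta_t\eta_t'$ the corresponding bound is $\kappa n^{-1/\kappa}$.

For a fixed $k_0\ge1$, define

$$M=\sum_{1\le|k|\le k_0}R(k)R(k)',\qquad R(k)=\Sigma_y^{-1/2}\Sigma_y(k)\Sigma_y^{-1/2}.$$

This is the matrix of Lam and Yao for the standardized series, with lags of both signs. Its $r$th largest eigenvalue is

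$$\theta=\lambda_{\min}\Big\{\sum_{1\le|k|\le k_0}\Sigma_x(k)\Sigma_x(k)'\Big\}.\tag{2.3}$$

We set $\theta=\infty$ if $r=0$. For $r=1$, $\theta$ is the sum of the squared autocorrelations of $x_t+\eta_t$. The integer $k_0$ is arbitrary and is not used by the estimator.

### 2.2. Estimation for $r$

Let $Y$ be the $n\times p$ data matrix and $\mathcal V$ the column space of $(\mathbf 1,Y)$. For an $n\times n$ matrix $B$, write $\tau(B)=n^{-1}\operatorname{tr}B$. Fix $\delta\in(0,1/2]$.

*Weights.* For $\mu\in(0,\infty)^n$ put $D=\operatorname{diag}(\mu)$. Let $Q(\mu)$ be the orthogonal projection onto $(D^{-1/2}\mathcal V)^\perp$, and let $S(\mu)=D^{-1/2}Q(\mu)D^{-1/2}$. If the columns of $V_\perp$ form a basis of $\mathcal V^\perp$, then

$$S(\mu)=V_\perp(V_\perp'DV_\perp)^{-1}V_\perp',\qquad a'S(\mu)a=\min_{v\in\mathcal V}\sum_t(a_t-v_t)^2/\mu_t.$$

Let $\hat\mu$ maximize over $[\delta,1+\delta]^n$ the strongly concave function

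$$\Psi(\mu)=\log\det(V_\perp'DV_\perp)+\sum_t(\delta\log\mu_t-\mu_t).$$

Its $t$th partial derivative is $S(\mu)_{tt}+\delta/\mu_t-1$. This is nonnegative at $\mu_t=\delta$ and nonpositive at $\mu_t=1+\delta$. Hence $\nabla\Psi(\hat\mu)=0$, that is,

$$\hat\mu_t=Q(\hat\mu)_{tt}+\delta.\tag{2.4}$$

In the *weighted scheme* we use the point $\mu$ of $[\delta,1+\delta]^n$ nearest to $\hat\mu+\delta^3\xi$, where $\xi\sim N(0,I_n)$ is independent of the data. In the *unweighted scheme* we use $\mu=\mathbf 1$. In both cases put

$$Q=Q(\mu),\qquad K=\operatorname{diag}(Q)-Q,\qquad \hat\nu^2=\frac{\tau(K^2)}{1-\delta}=\frac{\sum_tQ_{tt}(1-Q_{tt})}{n(1-\delta)}.$$

Thus $K$ is the weighted hat matrix with its diagonal removed.

*Traces.* Divide the sample into the first $n_1=n-n_2$ and the last $n_2=\lceil\delta n\rceil$ times. Let $\Xi_i$ be the projection onto the vectors which are supported on the $i$th part and sum to zero. With $(L_k)_{st}=1(s=t+k)$, put

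$$N_k=(n/n_1)\,\Xi_1L_k\Xi_1,\qquad \check N_k=(n/n_2)\,\Xi_2L_k\Xi_2.$$

A *word* is a nonempty sequence $w=(k_1,\dots,k_\ell)$ of nonzero integers, with length $|w|=\ell$ and adjoint $w^*=(-k_\ell,\dots,-k_1)$. A *polynomial* is a finite real linear combination $f=\sum_wf_ww$. Words are multiplied by concatenation. Define

$$T(w)=\operatorname{tr}(\check N_{k_1}KN_{k_2}K\cdots N_{k_\ell}K),\qquad T(f)=\sum_wf_wT(w),$$

$$\|f\|_\nu=\sum_{\ell\ge1}\nu^\ell\Big(\sum_{|w|=\ell}f_w^2\Big)^{1/2}.$$

Note that $\|fg\|_\nu\le\|f\|_\nu\|g\|_\nu$ and $\|f^*\|_\nu=\|f\|_\nu$.

*The estimator.* For a polynomial $\pi$, let $\pi^{[m]}$ be the result of $m$ iterations of the purification map $\varphi(t)=3t^2-2t^3$ of [16]. Put

$$f_{\pi,m}=\pi^{[m]}+\pi^{[m]*}-\pi^{[m]*}\pi^{[m]}.$$

Enumerate the polynomials with rational coefficients once and for all. Call $\pi$ *admissible* for a scheme if it is among the first $m$ of them, involves only lags $|k|\le m$, and satisfies $\|\pi\|_{\hat\nu}\le1/8$. Define

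$$\hat r_m=\text{the integer nearest to }\max\{0,\ \max T(f_{\pi,m})\}.\tag{2.5}$$

The inner maximum is over $\delta\in\{1/2,\dots,1/m\}$, both schemes, and all admissible $\pi$. The estimator depends on the data only through $\mathcal V$, and is therefore affine invariant.

## 3. Estimation properties

### 3.1. What the traces estimate

Let $X$, $\eta$ and $Z$ have rows $x_t'$, $\eta_t'$ and $z_t'$. For the weights $\mu$ of a given scheme, define $Q_0,S_0,K_0,\nu_0$ in the same way as $Q,S,K,\hat\nu$, with $\mathcal V$ replaced by the column space of $Z$. Put

$$F=Q_0D^{-1/2}(X+\eta),\qquad \Omega=F'F/n,\qquad d=\tau(Q_0D^{-1/2}),$$

$$H_k=d^2\,\Omega^{-1/2}\Sigma_x(k)\Omega^{-1/2}.\tag{3.1}$$

Let $f(H)$ be the $r\times r$ matrix obtained from $f$ by replacing each word $w$ with $H_w=H_{k_1}\cdots H_{k_\ell}$. Let $\mathcal E_m$ be the event that $\Omega$ is invertible for all schemes in (2.5), and that for all their admissible $\pi$,

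$$|T(f_{\pi,m})-\operatorname{tr}f_{\pi,m}(H)|\le1/4.$$

**Proposition 1.** *Let (C1) and (C2) hold, and let $\limsup p/n<1$. For each fixed $m\ge2$ and an absolute constant $C_0$,*

$$\limsup_{n\to\infty}P(\mathcal E_m^c)\le C_0m^4\exp(5\kappa m^{10})\,2^{-2^m}.$$

Since $H_{-k}=H_k'$, we have

$$\operatorname{tr}f_{\pi,m}(H)=r-\|I_r-\pi^{[m]}(H)\|_F^2.\tag{3.2}$$

Hence $\hat r_m\le r$ on $\mathcal E_m$, however weak the serial dependence is. To reach $r$ we need a polynomial with a small norm whose value at $H$ is close to $I_r$.

### 3.2. Consistency above the threshold

Our main class of noise distributions is defined by two further conditions.

**(C3)** The $\varepsilon_t$ are independent and identically distributed, and $E(a'\tilde y_t)^4\le\kappa\|a\|^4$ for all $a$.

**(C4)** For each $\gamma>0$ there is a $\zeta>0$, not depending on $n$, such that $P(\tilde y_t'B\tilde y_t\le\zeta\operatorname{tr}B)\le\gamma$ for all nonzero $B\succeq0$ with $\|B\|\le\zeta\operatorname{tr}B$.

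Condition (C4) holds if the projections $a'\tilde y_t$ with $\|a\|=1$ have uniformly bounded densities. It also holds if the noise is a linear transformation of independent variables with bounded kurtosis. Neither condition requires independent components or concentration of quadratic forms, and neither restricts the eigenvalues of the noise covariance.

We consider three classes of models, all satisfying (C1) and (C2).

| Class | Further assumption | Threshold for $0\le c<1$ |
|---|---|---|
| G | independent Gaussian noise vectors | $\theta_{\rm G}(c)=c/(1-c)$ |
| I | (C3) and (C4) | $\theta_{\rm I}(c)$ in (3.3) |
| E | none | $\theta_{\rm E}(c)=c/(1-c)^3$ |

Here

$$\theta_{\rm I}(c)=\max_{a\ge1}\Big(\frac{a^2}{1-c}-a^3\Big)=\begin{cases}\dfrac{c}{1-c},&c\le1/3,\\[2mm]\dfrac{4}{27(1-c)^3},&c>1/3.\end{cases}\tag{3.3}$$

For $c\ge1$ all three thresholds are defined to be infinite.

**Theorem 1.** *There is a universal sequence $m_n\to\infty$ for which $\hat r=\hat r_{m_n}$ is computable in polynomial time and has the following properties. Let (C1) and (C2) hold, and let $p/n\to c\in[0,1)$.*

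(i) *$P(\hat r>r)\to0$.*

(ii) *If the models belong to class $\star\in\{\mathrm G,\mathrm I,\mathrm E\}$ and $\liminf\theta>\theta_\star(c)$, then $P(\hat r=r)\to1$.*

**Remark 1.** (i) The theorem holds along every sequence of models. It is therefore uniform over each class, once $k_0$, the constants in the conditions and the margin above the threshold are fixed.

(ii) The proof shows that $\hat r$ is consistent when $d^4\theta/\|\Omega\|^2$ stays above $\hat\nu^2$ by a fixed margin for one scheme. Without weights, the noise in the factor directions may be concentrated on observations of low leverage, which inflates $\Omega$. Equation (2.4) prevents this, since it gives $S(\hat\mu)_{tt}\le1$ for every $t$. Writing $q_t=Q(\hat\mu)_{tt}$ and letting $\delta\to0$, the condition becomes

$$\theta>\frac{n^{-1}\sum_tq_t(1-q_t)}{(n^{-1}\sum_tq_t^{1/2})^4}.\tag{3.4}$$

The largest value of the right-hand side, subject to $n^{-1}\sum_tq_t=1-c$, is (3.3).

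(iii) The estimator is designed to establish the threshold. The sequence $m_n$ grows very slowly, and we make no claim about performance in moderate samples.

## 4. Least favorable noise

**Theorem 2.** *Let $p/n\to c\in(0,\infty)$, $\star\in\{\mathrm G,\mathrm I,\mathrm E\}$ and $0<\theta_0<\theta_\star(c)$. Then $k_0$ and the constants in the conditions can be chosen so that*

$$\liminf_{n\to\infty}\ \inf_{\tilde r}\ \sup P(\tilde r\ne r)>0.$$

*The infimum is over all estimators, possibly randomized. The supremum is over the models of class $\star$ with $r\le1$ and $\theta\ge\theta_0$.*

**Corollary 1.** *The functions $\theta_{\rm G},\theta_{\rm I},\theta_{\rm E}$ are the exact minimax thresholds for their classes. For $0<c<1$, Gaussian noise is least favorable in class I if and only if $c\le1/3$.*

The models behind Theorem 2 are simple. Let $b_t$ be independent copies of a variable $b$ with $Eb=1$ which takes at most two values, both positive. Let $g_t$ be independent $N(0,I_p)$ vectors. Let $x_t$ be a scalar Gaussian moving average with $k_0+1$ equal coefficients and variance $\sigma^2<1$. These three sequences are independent. For a unit vector $v$, we compare

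$$y_t=b_t^{-1/2}g_t\tag{4.1}$$

with

$$y_t=b_t^{-1/2}(I-vv')g_t+\omega\big[x_t+\{(1-\sigma^2)b_t\}^{1/2}v'g_t\big]v,\tag{4.2}$$

where $\omega^{-2}=\sigma^2+(1-\sigma^2)Eb^2$. Both are then subjected to an unknown linear transformation. In (4.2) the noise is small in the factor direction exactly when it is large in all other directions. The most informative observations thus have leverage close to one, and are used up in learning the covariance matrix.

**Remark 2.** (i) For $\theta=4$, the critical values of $n/p$ in classes G, I and E are $5/4$, $3/2$ and $2$.

(ii) All three classes are closed under nonsingular linear transformations. Large loadings therefore do not help unless the noise covariance is restricted. The blessing of dimensionality observed in [13] requires such a restriction.

(iii) We do not treat the case $\theta=\theta_\star(c)$, a diverging $r$, or correlation between the factors and past noise, which is permitted in [13]. If the noise is independent over time but the fourth moment bound in (C3) and condition (C4) are dropped, our results place the threshold between $\theta_{\rm I}$ and $\theta_{\rm E}$. These differ by a factor of at most $27/4$.

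## Appendix

Constants $C$ do not depend on $n$, and constants $C_0$ are absolute. Passing to subsequences, we may assume that $r$ is fixed. A matrix is *hollow* if its diagonal is zero. We write $J=\mathbf 1\mathbf 1'/n$, and $e_t$ for the coordinate vectors.

**Lemma 1.** *Let $\Pi$ be a uniform random permutation matrix, and let $\Pi_1,\Pi_2,\dots$ equal $\Pi$ and $\Pi'$ alternately, starting with either. Let $B_i,\tilde B_i$ be deterministic hollow matrices, and $a,b$ deterministic vectors, all of norm at most one. For fixed $\ell$, the following hold uniformly as $n\to\infty$.*

(i) *$E\{a'(\Pi_1B_1\Pi_2\cdots B_{\ell-1}\Pi_\ell-JB_1J\cdots B_{\ell-1}J)b\}^2\to0$.*

(ii) *If $W=B_0\Pi_1B_1\cdots\Pi_\ell B_\ell$, and $\tilde W$ is formed likewise from the $\tilde B_i$, then $E\tau(W'\tilde W)=\prod_{i=0}^\ell\tau(B_i'\tilde B_i)+o(1)$.*

**Proof.** By symmetry take $\Pi_1=\Pi$. A product containing $J$ has rank at most one. Hence, once (i) is known for $j$ permutation factors, it gives

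$$E\,n^{-1}\sum_tW_{tt}^2\to0\tag{A.1}$$

for $W=B_0\Pi_1B_1\cdots\Pi_jB_j$, even if $B_0$ and $B_j$ are not hollow.

(i) We use induction on $\ell$. Write the first product as $a'\Pi v$, and let $\phi$ be the difference in braces, so that $|\phi|\le2$. For indices $s,t$, put $h=e_s-e_t$ and $R=I-hh'$. A superscript $st$ indicates that $\Pi$ is replaced by $R\Pi$, which has the same law. Since $e_t'R=e_s'$,

$$E(a'\Pi v\,\phi)=n^{-1}\sum_{s,t}a_tE(e_s'\Pi v^{st}\phi^{st}).$$

We show that the superscripts may be removed.

Expand every $R$. Then $e_s'\Pi(v^{st}-v)$ is a sum of boundedly many terms, each at most $C|e_s'Wh||h'u|$ in absolute value. Here $W$ is an initial segment of the product with at least two permutation factors, $\|u\|\le1$, and neither depends on $s,t$. By the Cauchy–Schwarz inequality,

$$n^{-1}\sum_{s,t}|a_t|(|W_{ss}|+|W_{st}|)(|u_s|+|u_t|)\le2\Big(n^{-1}\sum_sW_{ss}^2\Big)^{1/2}+2n^{-1/2}.$$

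If $W$ has fewer than $\ell$ permutation factors, (A.1) applies. Otherwise $W=\Pi W_1\Pi'$, whose diagonal is a permutation of that of $W_1$. The matrix $W_1$ is either hollow or covered by (A.1) with $j=\ell-2$.

Similarly, $|\phi^{st}-\phi|$ is bounded by finitely many terms $C(u_s^2+u_t^2)$ with $\|u\|\le1$, and

$$n^{-1}\sum_{s,t}|a_t||(\Pi v)_s|(u_s^2+u_t^2)\le2n^{-1/2}.$$

Thus $E(a'\Pi v\,\phi)=E(a'Jv\,\phi)+o(1)$. The difference between $a'Jv$ and $a'JB_1J\cdots Jb$ is zero if $\ell=1$, and otherwise tends to zero in mean square by induction. Hence $E\phi^2\to0$.

(ii) The case $\ell=0$ is trivial. Write $W=B_0\Pi V$, $\tilde W=\tilde B_0\Pi\tilde V$ and $B_0'\tilde B_0=\Lambda+B$, with $\Lambda$ diagonal and $B$ hollow. The contribution of $B$ is $o(1)$ by (A.1). That of $\Lambda$ is $n^{-1}\sum_tE\{\lambda_t(\tilde VV')_{tt}\}$, where $\lambda_t=(\Pi'\Lambda\Pi)_{tt}$.

Replace $\Pi$ by $\Pi R$ and average over $s$. Then $\lambda_t$ becomes $\lambda_s$. The $t$th rows of $V$ and $\tilde V$ change in norm by at most a finite sum of terms $C(|U_{tt}|+|U_{ts}|)$, where $U$ is an initial segment of $V$ or $\tilde V$. Each $U$ is hollow or satisfies (A.1), so these terms are negligible on average. Hence

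$$E\tau(W'\tilde W)=\tau(B_0'\tilde B_0)\,E\tau(V'\tilde V)+o(1),$$

and induction completes the proof. $\square$

By scaling and continuity, the lemma also applies to matrices of bounded norm whose diagonal entries are $O(1/n)$, such as $N_k$ and $\check N_k$.

**Proof of Proposition 1.** Fix a scheme.

*Step 1: removing the dependence of the weights on the factors.* On $[\delta,1+\delta]^n$ we have $-\nabla^2\Psi\succeq(\delta/3)I$. Hence, for all $\mu'$ in this cube,

$$\|\hat\mu-\mu'\|\le3\|\nabla\Psi(\mu')\|/\delta.\tag{A.2}$$

Let $\hat\mu^\circ$ be the analogue of $\hat\mu$ for the column space of $Z$. For any weights, $Q_0-Q$ is a projection of rank at most $r$. Thus $\|\nabla\Psi(\hat\mu^\circ)\|\le\sqrt r/\delta$, and $\|\hat\mu-\hat\mu^\circ\|\le3\sqrt r/\delta^2$.

Let $P^\circ$ be the law under which $\mu$ is generated from $\hat\mu^\circ$ instead of $\hat\mu$. The likelihood ratio between $N(\hat\mu,\delta^6I)$ and $N(\hat\mu^\circ,\delta^6I)$ has second moment $\exp(\|\hat\mu-\hat\mu^\circ\|^2/\delta^6)$. So every event $\mathcal A$ determined by $(X,\eta,Z,\mu)$ satisfies

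$$P(\mathcal A)^2\le\exp(9r\delta^{-10})P^\circ(\mathcal A).\tag{A.3}$$

In the unweighted scheme put $P^\circ=P$. We now work under $P^\circ$. By (A.3), all $o_P(1)$ statements below hold under $P$ as well.

The rows $(\eta_t,z_t,\mu_t)$ are exchangeable and independent of $X$. We may therefore generate them by applying an independent uniform $\Pi$ to a copy. Let $\mathcal F$ be generated by $X$ and this copy. Then $\Pi'Q_0\Pi$, $\Pi'D\Pi$ and $\Pi'\eta$ are $\mathcal F$-measurable. We apply Lemma 1 conditionally on $\mathcal F$, noting that $\|X\|_F^2+\|\eta\|_F^2=O_P(n)$.

*Step 2: bilinear forms.* We first show that

$$\Omega=\tau(S_0)\Sigma_x(0)+n^{-1}\eta'S_0\eta+o_P(1).\tag{A.4}$$

Indeed $n\Omega=(X+\eta)'S_0(X+\eta)$ and $\|JX\|_F^2=o_P(n)$. By Lemma 1(i), the cross terms are negligible, and so is the contribution of the hollow part of $S_0$ to $X'S_0X$. For the diagonal part, apply Lemma 1(i) with $\ell=1$ to the vectors $(x_{ti}x_{tj})_t$, and use (C2). Since $\tau(S_0)\ge(n-p-1)/(2n)$, it follows that $\|\Omega^{-1}\|\le C$ with probability tending to one.

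Call a *link* a product $W=NK_0N\cdots K_0N$, where each $N$ is some $N_k$ or $\check N_k$. A single $N$ is also a link. Splitting $\Pi'Q_0D^{-1/2}\Pi$ into its hollow part $B$ and its diagonal $\operatorname{diag}(g)$, we can write each column of $F$ as

$$\Pi a+\Pi B\Pi'x+\operatorname{diag}(x)\Pi g.$$

Here $x$ is the corresponding column of $X$, the vector $a$ is $\mathcal F$-measurable with $\|a\|^2=O_P(n)$, and the entries of $g$ are bounded with average $d$.

Truncating the entries of $x$ at a level $L$ changes $n^{-1/2}x$ by at most $\kappa/L^2$ in mean square. So we may treat $\operatorname{diag}(x)$ as bounded, absorb it into the adjacent $N$, and let $L\to\infty$ afterwards. Lemma 1(i) then allows us to replace every $\Pi$ and $\Pi'$ by $J$.

Since $NJ=JN=0$, the only surviving term is that in which $W$ is a single $N$ and both end vectors are of the third type. By (C2),

$$n^{-1}F'WF=\begin{cases}d^2\Sigma_x(k)+o_P(1),&W=N_k\text{ or }\check N_k,\\ o_P(1),&\text{for all other links}.\end{cases}\tag{A.5}$$

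The same argument gives

$$\max_{i,j}E\{(e_i'\Pi'W\Pi e_j)^2+n^{-1}\|e_i'\Pi'WF\|^2\mid\mathcal F\}=o_P(1).\tag{A.6}$$

*Step 3: the signal.* Let $\Theta=Q_0-Q=n^{-1}F\Omega^{-1}F'$ and $\Delta=\operatorname{diag}(\Theta)$. Then $K=K_0+\Theta-\Delta$ and $\operatorname{tr}\Theta=\operatorname{tr}\Delta=r$. We claim that for every link,

$$\sum_t\Delta_{tt}|W_{tt}|+\|\Delta^{1/2}W\Theta\|_F+\|\Delta^{1/2}W\Delta^{1/2}\|_F=o_P(1).\tag{A.7}$$

We have $\Delta_{tt}\le C(\Delta_t^\eta+\Delta_t^x)$, where $n\Delta_t^\eta$ and $n\Delta_t^x$ are the squared norms of the $t$th rows of $Q_0D^{-1/2}\eta$ and $Q_0D^{-1/2}X$. The vector $\Pi'\Delta^\eta$ is $\mathcal F$-measurable, and its entries sum to $O_P(1)$. So (A.6) handles the terms which involve only $\Delta^\eta$.

Up to the order of its rows, each entry of $Q_0D^{-1/2}X$ has the form $\alpha'\Pi'x$, where $\alpha$ is $\mathcal F$-measurable, $\alpha'\mathbf 1=0$ and $\|\alpha\|\le C$. Expand its fourth power according to the pattern of equal indices. Each conditional mixed moment of the entries of $\Pi'x$ is at most $n^{-1}\sum_tx_t^4$ in absolute value. Its coefficient is a polynomial in the power sums of $\alpha$, all of which are bounded. Hence $\sum_t(\Delta_t^x)^2=O_P(1/n)$. Together with (A.6) and the Cauchy–Schwarz inequality, this handles the remaining terms in (A.7).

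Expand $T(w)$ using $K=K_0+\Theta-\Delta$, and let $T_0(w)$ be the term containing only $K_0$. Every other term has the form $\pm\operatorname{tr}(\Lambda_1W_1\cdots\Lambda_jW_j)$, with links $W_i$ and $\Lambda_i\in\{\Theta,\Delta\}$. For $j\ge2$ it is bounded by the cyclic product $\prod_i\|\Lambda_i^{1/2}W_i\Lambda_{i+1}^{1/2}\|_F$, whose factors are bounded. So (A.7) removes all terms containing $\Delta$, and (A.5) evaluates the others. For each fixed polynomial $f$ we obtain

$$T(f)=\operatorname{tr}f(H)+T_0(f)+o_P(1).\tag{A.8}$$

*Step 4: the noise.* Group the words of $f$ by their length $\ell$ and their first lag $k$. Each group contributes $\operatorname{tr}(\check N_kB)$ to $T_0(f)$, where

$$B=\sum_{|w|=\ell,\ k_1=k}f_w\,K_0N_{k_2}K_0\cdots N_{k_\ell}K_0.$$

Since $\tau(N_i'N_j)\to1(i=j)/(1-\delta)$, Lemma 1(ii) gives

$$E\{\tau(B'B)\mid\mathcal F\}\le\nu_0^{2\ell}\sum_{|w|=\ell,\ k_1=k}f_w^2+o(1).$$

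A permutation of the last $n_2$ times commutes with every $N_j$. Thus the conditional law of $B$ is invariant under conjugation by such permutations. So $\operatorname{tr}(\check N_kB)$ has the conditional law of

$$(n/n_2)\sum_t\bar B_{\sigma(t),\sigma(t+k)},\qquad \bar B=\Xi_2B\Xi_2,$$

where $\sigma$ is an independent uniform permutation of these times.

In the second moment of the sum over $t$, the $O(n_2)$ pairs with overlapping indices contribute at most $C_0\|B\|_F^2/n_2$. The other pairs contribute at most $C_0n_2^{-2}|\sum\bar B_{ij}\bar B_{i'j'}|$, summed over distinct $i,j,i',j'$. The rows and columns of $\bar B$ sum to zero. By inclusion–exclusion, the last sum is therefore a fixed linear combination of

$$(\operatorname{tr}\bar B)^2,\qquad \operatorname{tr}\bar B^2,\qquad \|\bar B\|_F^2,\qquad \sum_i\bar B_{ii}^2.$$

Each is at most $n_2\|B\|_F^2$ in absolute value. Hence the conditional second moment of $\operatorname{tr}(\check N_kB)$ is at most $C_0\delta^{-3}E\{\tau(B'B)\mid\mathcal F\}$. If $f$ involves only lags up to $m$ and $\delta\ge1/m$, summing over $k$ and $\ell$ yields

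$$E\{T_0(f)^2\mid\mathcal F\}^{1/2}\le C_0m^2\|f\|_{\nu_0}+o(1).\tag{A.9}$$

In any submultiplicative norm, $\|\varphi(\pi)\|\le4\|\pi\|^2$ when $\|\pi\|\le1/2$. Consequently

$$\|\pi\|\le1/8\quad\text{implies}\quad\|\pi^{[m]}\|\le2^{-2^m}/4.\tag{A.10}$$

Also $\hat\nu^2-\nu_0^2=O(1/n)$. So admissibility implies $\|f_{\pi,m}\|_{\nu_0}\le2^{-2^m}+o(1)$. Now apply (A.8), (A.9), Chebyshev's inequality and (A.3) to each of the at most $2m^2$ choices of a scheme and a polynomial. This proves the proposition. $\square$

Theorem 1 requires two more lemmas.

**Lemma 2.** *Let $H_k$, $1\le|k|\le k_0$, be $r\times r$ matrices with $H_{-k}=H_k'$ and $\sum_kH_kH_k'\succ\nu^2I_r$. Then there is a polynomial $\pi$ in these lags, with rational coefficients, such that $\|\pi\|_\nu<1/8$ and $\|\pi(H)-I_r\|<1/8$.*

**Proof.** Choose $\rho>\nu$ with $\sum_kH_k'H_k\succeq\rho^2I_r$, and put $|f|^2=\sum_w\rho^{2|w|}f_w^2$. Then $\|f\|_\nu\le C|f|$. Let $\mathcal J$ be the set of limits of $f_j(H)$ along sequences with $|f_j|\to0$. It suffices to show that $I_r\in\mathcal J$.

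The set $\mathcal J$ is a linear subspace of the algebra generated by the $H_k$. It is closed under transposition and under multiplication by each $H_k$, so it is an algebra.

We claim that $\operatorname{dist}(f(H),\mathcal J)\le C|f|$. Otherwise there are $f_j$ with $|f_j|\to0$ for which the component of $f_j(H)$ orthogonal to $\mathcal J$ has norm one. Subtract polynomials $g_j$, with $|g_j|\to0$, whose values approximate the component in $\mathcal J$. A subsequential limit of $(f_j-g_j)(H)$ is then a nonzero element of $\mathcal J\cap\mathcal J^\perp$, which is impossible.

Suppose that all of $\mathcal J$ annihilates a vector $a$. The claim gives $\|f(H)a\|\le C|f|$ for all $f$. By duality, $\sum_w\rho^{-2|w|}\|H_wa\|^2<\infty$. But $\sum_{|w|=\ell}\|H_wa\|^2\ge\rho^{2\ell}\|a\|^2$ for every $\ell$, so $a=0$.

Thus $\sum_iB_i'B_i$, taken over a basis $\{B_i\}$ of $\mathcal J$, is an invertible element of $\mathcal J$. The Cayley–Hamilton theorem now gives $I_r\in\mathcal J$. $\square$

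**Lemma 3.** *Let (C1)–(C4) hold, and let $p/n\to c<1$. In the weighted scheme with fixed $\delta$,*

$$n^{-1}\eta'S_0\eta\preceq(1+\delta^2)\operatorname{Var}(\eta_t)+o_P(1)I_r.$$

**Proof.** The left-hand side is $O_P(1)$. Using a finite net, it suffices to treat one unit linear combination of the components of $\eta_t$. We denote it again by $\eta_t$, and its variance by $s^2\leq1$. By (C3), $E\eta_t^4\le C$ and $E(a'z_t)^4\le C\|a\|^4$. Put $\rho=n^{9/10}$.

*Step 1: population weights.* For a measurable $\psi$ with values in $[\delta,1+\delta]$, let $D_\psi=\operatorname{diag}\{\psi(z_t)\}$. The functional

$$E\Big[\log\det(D_\psi+ZZ'/\rho)+\sum_t\{\delta\log\psi(z_t)-\psi(z_t)\}\Big]$$

is concave and continuous on a closed bounded convex subset of $L^2$. It therefore has a maximizer $\psi$. Put $\mu_t^*=\psi(z_t)$ and $S^*=(D_\psi+ZZ'/\rho)^{-1}$. As for (2.4), the first-order conditions give

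$$E(S_{tt}^*\mid z_t)=1-\delta/\mu_t^*.\tag{A.11}$$

Let $G=(\rho I+\sum_tz_tz_t'/\mu_t^*)^{-1}$ and

$$\mathcal R=\eta'S^*\eta=\min_\beta\Big\{\sum_t(\eta_t-z_t'\beta)^2/\mu_t^*+\rho\|\beta\|^2\Big\},$$

with minimizer $\hat\beta$. Subscripts in parentheses indicate deleted observations. Put

$$k_t=z_t'G_{(t)}z_t,\qquad u_t=\eta_t-z_t'\hat\beta,\qquad \tilde u_t=\eta_t-z_t'\hat\beta_{(t)}.$$

The usual deletion identities are

$$S_{tt}^*=(\mu_t^*+k_t)^{-1},\qquad u_t=\mu_t^*S_{tt}^*\tilde u_t,\qquad \mathcal R-\mathcal R_{(t)}=S_{tt}^*\tilde u_t^2.\tag{A.12}$$

*Step 2: the size of $\mathcal R$.* For $i\ne j$ put $k=z_i'G_{(ij)}z_j$ and $a_i=\mu_i^*+z_i'G_{(ij)}z_i$, and define $a_j$ likewise. Inverting a $2\times2$ Schur complement gives

$$-S_{ij}^*=\frac{k}{a_ia_j-k^2}=\sum_{l\ge0}\frac{k^{2l+1}}{(a_ia_j)^{l+1}}.$$

Given the other observations, each summand is a positive semidefinite kernel in $(z_i,z_j)$. Observations $i$ and $j$ are independent and identically distributed, and the series of absolute values is at most $1/\delta$. Hence $E(\eta_iS_{ij}^*\eta_j)\le0$.

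Given $z_t$, the variables $S_{tt}^*$ and $\eta_t$ are independent. By (A.11) we conclude that $E\mathcal R\le ns^2$.

Since $\|\hat\beta_{(t)}\|^2\le\|\eta\|^2/(\delta\rho)$, we have $E\tilde u_t^4\le Cn^{1/5}$. The Efron–Stein inequality and (A.12) give $\operatorname{Var}\mathcal R\le Cn^{6/5}$. Therefore

$$\mathcal R/n\le s^2+o_P(1).\tag{A.13}$$

*Step 3: the trace of $G$.* We have the identity

$$\sum_t\frac{k_t}{\mu_t^*+k_t}=p-r+1-\rho\operatorname{tr}G.\tag{A.14}$$

Deleting one observation changes $\operatorname{tr}G$ by at most $1/\rho$. So $\operatorname{Var}(\operatorname{tr}G_{(1)})\le n/\rho^2\to0$.

Suppose that $E\operatorname{tr}G_{(1)}\to\infty$ along a subsequence. Since $\|G_{(1)}\|\le1/\rho$, the constant coordinate of $z_1$ is negligible, and (C4) gives $k_1\to\infty$ in probability. Taking expectations in (A.14) then contradicts $c<1$. Thus

$$E\operatorname{tr}G\le E\operatorname{tr}G_{(1)}\le C.$$

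*Step 4: comparison of the weights.* For $j\ne1$, deleting observation $j$ changes $k_1$ by at most $(z_1'G_{(1j)}z_j)^2/\delta$. By the Efron–Stein inequality,

$$E\operatorname{Var}(S_{11}^*\mid z_1)\le CnE\|z_1\|^4/\rho^4\le Cn^{-3/5}.$$

The variational formulas give $S(\mu^*)\preceq S^*$. By (A.14) and Step 3,

$$\operatorname{tr}[D_\psi\{S^*-S(\mu^*)\}]\le r+\rho\operatorname{tr}G=o_P(n).$$

By (A.11), the $t$th component of $\nabla\Psi(\mu^*)$ is $S(\mu^*)_{tt}-E(S_{tt}^*\mid z_t)$. All diagonal entries here are bounded by $1/\delta$. Hence $\|\nabla\Psi(\mu^*)\|^2=o_P(n)$, and (A.2) gives

$$\|\hat\mu-\mu^*\|^2=o_P(n).\tag{A.15}$$

*Step 5: the residuals.* By (A.12) and Step 2, $E(S_{11}^*\tilde u_1)^2\le1/\delta$. By Step 3, $E(1/S_{11}^*)\le C$. Hölder's inequality gives $E|\tilde u_1|^{2/3}\le C$.

Given the other observations, $\tilde u_1$ has second moment $s^2+\|\hat\beta_{(1)}\|^2$, by (2.2), and fourth moment at most $C(1+\|\hat\beta_{(1)}\|^4)$. The Paley–Zygmund inequality therefore gives $\|\hat\beta_{(1)}\|=O_P(1)$.

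By strong convexity and (A.12),

$$\rho\max_t\|\hat\beta-\hat\beta_{(t)}\|^2\le\max_t\tilde u_t^2/\delta=O_P(n^{3/5}).$$

So $\max_t\|\hat\beta_{(t)}\|=O_P(1)$. Since $|u_t|\le|\tilde u_t|$ and $E\{\tilde u_t^41(\|\hat\beta_{(t)}\|\le L)\}\le C(1+L^4)$, we conclude that $\sum_tu_t^4=O_P(n)$.

Finally, $1/\mu_t\le(1+\delta^2|\xi_t|)/\hat\mu_t$. Use Chebyshev's inequality in $\xi$, and then the Cauchy–Schwarz inequality with (A.15). This gives

$$\eta'S_0\eta\le\sum_t\frac{u_t^2}{\mu_t}\le(1+\delta^2)\sum_t\frac{u_t^2}{\hat\mu_t}+o_P(n)\le(1+\delta^2)\mathcal R+o_P(n).$$

The lemma follows from (A.13). $\square$

**Proof of Theorem 1.** Proposition 1 holds along every sequence of models. Hence for each $m$ there is an $n_m$ such that, for $n\ge n_m$,

$$P(\mathcal E_m^c)\le2C_0m^4\exp(5m^{11})2^{-2^m}$$

for all models with $\kappa=m$ and $p\le(1-1/m)n$. The bound tends to zero as $m\to\infty$. Take $n_m$ increasing, and larger than both $m^5$ and the total length of the words which can occur in (2.5). Put $m_n=\max\{m:n_m\le n\}$. Then $P(\mathcal E_{m_n})\to1$, and (3.2) proves (i).

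The traces require polynomially many matrix products. Projected gradient ascent finds $\hat\mu$ to accuracy $1/n$ in polynomial time. An error of this size changes the joint law of the perturbed weights by $o(1)$ in total variation.

For (ii), let $r\ge1$. It suffices to find one fixed scheme and an $\alpha>0$ such that

$$P\{d^4\theta/\|\Omega\|^2\ge\hat\nu^2+\alpha\}\to1.\tag{A.16}$$

Indeed, (2.3) and (3.1) give $\sum_kH_kH_k'\succeq d^4\theta\|\Omega\|^{-2}I_r$. So, with probability tending to one, $(H,\hat\nu)$ lies in a fixed compact set on which Lemma 2 applies. The conclusions of that lemma are open conditions, so finitely many polynomials serve the whole set.

For large $n$, one of them is thus admissible and satisfies $\|I_r-\pi(H)\|\le1/8$. Since $1-\varphi(t)=\varphi(1-t)$, (A.10) gives $\|I_r-\pi^{[m_n]}(H)\|\to0$. By (3.2), $P(\hat r=r)\to1$.

*Classes E and G.* Use the unweighted scheme. Then $d=\tau(Q_0)\ge1-c-o(1)$, and Jensen's inequality gives $\hat\nu^2\le d(1-d)/(1-\delta)+o(1)$.

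In class E, (A.4), (C2) and (2.2) give $\|\Omega\|\le1+o_P(1)$. So (A.16) holds for small $\delta$ when $\liminf\theta>c/(1-c)^3$.

In class G, the matrix $\eta$ is independent of $Z$. Hence $n^{-1}\eta'Q_0\eta=d\operatorname{Var}(\eta_t)+o_P(1)$ and $\Omega=dI_r+o_P(1)$. Now $\liminf\theta>c/(1-c)$ suffices.

*Class I.* Use the weighted scheme. Put $q_t=Q(\hat\mu)_{tt}$, and let $\langle\cdot\rangle$ denote the average over $t$.

For a subspace $\mathcal U$ and a diagonal $\Lambda$, the projection $Q_s$ onto $e^{s\Lambda}\mathcal U$ has derivative $(I-Q_s)\Lambda Q_s+Q_s\Lambda(I-Q_s)$. Its Frobenius norm is at most $\|\Lambda\|_F$. With probability tending to one, $\|\mu-\hat\mu\|\le2\delta^3\sqrt n$, and therefore

$$\|Q(\mu)-Q(\hat\mu)\|_F\le\tfrac12\|\log\mu-\log\hat\mu\|\le\delta^2\sqrt n.$$

On this event (2.4) gives

$$\tau(S_0)\le1+3\delta+o(1),\qquad d\ge\langle q^{1/2}\rangle-C_0\sqrt\delta,\qquad \hat\nu^2\le\langle q(1-q)\rangle+C_0\delta.$$

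By (A.4), Lemma 3 and (2.2), we also have $\|\Omega\|\le1+3\delta+o_P(1)$.

Put $\bar q=\langle q\rangle\ge1-c-o(1)$ and $a=\langle q^2\rangle/\bar q^2\ge1$. Hölder's inequality gives $\bar q^3\le\langle q^{1/2}\rangle^2\langle q^2\rangle$, that is, $\langle q^{1/2}\rangle^2\ge\bar q/a$. Consequently

$$\frac{\langle q(1-q)\rangle}{\langle q^{1/2}\rangle^4}\le\frac{a^2}{\bar q}-a^3\le\theta_{\rm I}(c)+o(1).$$

Since $\langle q^{1/2}\rangle\ge\bar q$ is bounded away from zero, (A.16) holds for small $\delta$. $\square$

We turn to the lower bound. Any $n\times p$ matrix of rank $p$ factors uniquely as $UR$, where $U'U=I_p$ and $R$ is upper triangular with a positive diagonal. We call $U$ its *frame*. For $p<n$, we give the factor direction the prior

$$v=\beta/\|\beta\|,\qquad \beta_j\sim N(0,f_j)\text{ independently},\qquad f_j=\frac{n-p}{(n-j)(n-j+1)}.\tag{A.17}$$

**Lemma 4.** *Let $p/n\to c\in(0,1)$. Let $\Gamma$ be an $n\times n$ covariance matrix with eigenvalues in $[1/C,C]$, such that $\tau(\Gamma)=1+O(n^{-1/2})$ and $\limsup\tau(\Gamma^2)<1/(1-c)$. Let $u\sim N(0,\Gamma)$, a standard Gaussian $n\times p$ matrix $G$, and $v$ as in (A.17) be independent. Then the law of the frame of $G(I-vv')+uv'$ is contiguous to the uniform law.*

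**Proof.** We use the fact that $\mathrm{KL}(P_n\|P_n')=O(1)$ makes $P_n$ contiguous to $P_n'$.

*Step 1: the length of $u$.* Let $w=u/\|u\|$. Given $w$, we have $\|u\|^2\sim\chi_n^2/s$ with $s=w'\Gamma^{-1}w$. The assumption on $\tau(\Gamma)$ gives $s=1+O_P(n^{-1/2})$. The divergence of this conditional law from $\chi_n^2$ is

$$(n/2)(s^{-1}-1+\log s)=O_P(1).$$

We may therefore replace $\|u\|^2$ by an independent $\chi_n^2$ variable. The resulting joint law has density $h(w)$ relative to the case $\Gamma=I$, where $h$ is the density of $w$ relative to the uniform law on the sphere.

*Step 2: the position of $w$ in the frame.* When $\Gamma=I$, the data matrix $UR$ is standard Gaussian and independent of $v$. Also $w=U\xi/\|\xi\|$, where $\xi=R\beta$ is independent of the uniform frame $U$. By Bartlett's decomposition, the entries of $R$ are independent, with $R_{jj}^2\sim\chi_{n-j+1}^2$ and standard normal entries above the diagonal.

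Condition on $R_{jj}$, on the $\beta_i$ with $i>j$, and on the rows of $R$ below the $j$th. Then

$$\xi_j\sim N(0,s_j),\qquad s_j=f_jR_{jj}^2+\sum_{i>j}\beta_i^2.$$

The choice (A.17) gives $Es_j=1$. Uniformly in $j$, we have $E(s_j-1)^4=O(n^{-2})$ and $Es_j^{-2}=O(1)$. By the chain rule and convexity,

$$\mathrm{KL}\{\xi\,\|\,N(0,I_p)\}\le\tfrac12\sum_jE(s_j-1-\log s_j)\le\tfrac12\sum_jE\frac{(s_j-1)^2}{s_j}=O(1).$$

For general $\Gamma$, the joint law of $(U,\xi)$ is multiplied by $h(U\xi/\|\xi\|)$, which integrates to one in $U$ for each $\xi$. Thus we may replace the law of $\xi/\|\xi\|$ by the uniform law. The frame then has density

$$L(U)=\int_{S^{p-1}}h(Ua)\,da,$$

where $da$ is the uniform probability measure.

*Step 3: a truncated second moment.* Choose $\chi>\limsup\tau(\Gamma^2)$ and $\alpha\in(0,1)$ with $(1-c)\chi<(1-\alpha)^2$. Divide the ordered eigenvalues of $\Gamma$ into a fixed number $l$ of consecutive groups, with nearly equal sizes $n_j$. Let $u_{(j)}$ and $w_{(j)}$ be the corresponding components of $u$ and $w$.

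For $u\sim N(0,\Gamma)$, call $u$ *good* if

$$\|u\|^2\ge(1-\alpha)n,\qquad w'\Gamma w\le\chi,\qquad \sum_j(n/n_j)\|w_{(j)}\|^4\le\chi.$$

By the law of large numbers, and Jensen's inequality within each group, $u$ is good with probability tending to one. Let $L_*\le L$ be the part of $L$ arising from good $u$. Under the uniform law, $E(L-L_*)\to0$. It remains to show that $EL_*^2=O(1)$.

The inner product of two independent uniform unit vectors in $\mathbb R^k$ has density $c_k(1-t^2)^{(k-3)/2}$, with $c_k$ increasing in $k$. By rotation invariance,

$$EL_*^2\le E\big[(1-\varrho^2)^{-(n-p)/2};\ u,\tilde u\text{ good}\big],\qquad \varrho=w'\tilde w,\tag{A.18}$$

where $\tilde u$ is an independent copy of $u$.

On $|\varrho|\le\alpha$, the integrand is at most

$$\exp\Big\{\frac{(1-p/n)(w'\tilde u)^2}{2(1-\alpha)^2}\Big\}.$$

Given a good $u$, the variable $w'\tilde u$ is centered Gaussian with variance at most $\chi$. So this part of (A.18) is bounded.

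For the other part, let $\varrho_j$ be the cosine between $u_{(j)}$ and $\tilde u_{(j)}$, and let $a_j=\|w_{(j)}\|\|\tilde w_{(j)}\|$. Then $\varrho=\sum_ja_j\varrho_j$ and $\sum_ja_j\le1$. For good $u,\tilde u$ we also have $\sum_j(n/n_j)a_j^2\le\chi$. By the inequalities of Jensen and Cauchy–Schwarz, for every $k\ge1$,

$$\varrho^{2k}\le\Big(\sum_ja_j|\varrho_j|^k\Big)^2\le\chi\sum_j(n_j/n)\varrho_j^{2k}.$$

Dividing by $k$ and summing gives

$$-n\log(1-\varrho^2)\le-\chi\sum_jn_j\log(1-\varrho_j^2).$$

For large $n$ we have $(1+\alpha)(1-p/n)\chi\le1-\alpha$. Hence, on $|\varrho|>\alpha$,

$$(1-\varrho^2)^{-(n-p)/2}\le e^{-\alpha^3(n-p)/2}\prod_j(1-\varrho_j^2)^{-(1-\alpha)n_j/2}.$$

The factors of the product are independent. If the direction of $\tilde u_{(j)}$ were uniform, the $j$th factor would have mean at most $2c_{n_j}\le n$. The actual density of this direction is at most $\gamma_j^{n_j/2}$, where $\gamma_j$ is the ratio of the extreme eigenvalues in group $j$. Since $\prod_j\gamma_j\le C^2$, the product has mean at most $n^lC^{n/l+1}$. For a sufficiently large fixed $l$, this part of (A.18) tends to zero. $\square$

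**Proof of Theorem 2.** First let $c<1$.

*Classes G and I.* Choose $\sigma$ in (4.2) so that

$$\sigma^4\sum_{1\le|k|\le k_0}\{1-|k|/(k_0+1)\}^2=\theta_0.$$

Then $\theta=\theta_0$, and $\sigma\to0$ as $k_0\to\infty$. Models (4.1) and (4.2) satisfy (C1)–(C4) uniformly in $n$ and $v$, and so do all their nonsingular linear transformations. They belong to class G when $b\equiv1$.

Put $B=\operatorname{diag}(b_1,\dots,b_n)$, and let $\Gamma_x$ be the covariance matrix of $(x_1,\dots,x_n)$. Given $B$, the matrix $B^{1/2}Y$ is standard Gaussian under (4.1). Under (4.2), with the prior (A.17), it has the form in Lemma 4, with

$$\Gamma=\omega^2\{B^{1/2}\Gamma_xB^{1/2}+(1-\sigma^2)B^2\}.$$

The eigenvalues of $\Gamma$ are bounded away from zero and infinity, $\tau(\Gamma)=1+O_P(n^{-1/2})$, and

$$\tau(\Gamma^2)\xrightarrow{P}\omega^4\big[\theta_0+E\{\sigma^2b+(1-\sigma^2)b^2\}^2\big].$$

For a sufficiently large fixed $k_0$, this limit is less than $1/(1-c)$ provided that

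$$\theta_0<(Eb^2)^2/(1-c)-Eb^4.\tag{A.19}$$

For $b\equiv1$, the right-hand side is $\theta_{\rm G}(c)$. If the law of $b$ approaches the law with mass $1/a$ at $a$ and the remaining mass at zero, it approaches $a^2/(1-c)-a^3$. So (A.19) can be arranged in class I for every $\theta_0<\theta_{\rm I}(c)$.

Let $U$ be the frame of $B^{1/2}Y$. By Lemma 4, applied conditionally on $B$, the law of $(B,U)$ under (4.2) is contiguous to its law under (4.1).

Suppose that the maximal error probability of an estimator tends to zero along a subsequence. Put $\phi(Y)=P(\tilde r\ge1\mid Y)$. The group of nonsingular upper triangular $p\times p$ matrices is solvable, and hence amenable. It therefore carries probability measures $\lambda_j$ such that the total variation distance between $\lambda_j$ and its left translate by any fixed group element tends to zero; see [9]. Put

$$\phi_j(Y)=\int\phi(YR)\,\lambda_j(dR).$$

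For fixed $n$ and every $R_0$ in the group,

$$\phi_j(YR_0)-\phi_j(Y)\to0\qquad\text{as }j\to\infty.\tag{A.20}$$

The classes are invariant under the group. So, uniformly in $j$, $E\phi_j(Y)\to0$ under (4.1) and $E\phi_j(Y)\to1$ under (4.2). By (A.20) and dominated convergence, we can choose $j=j_n$ so that

$$E|\phi_j(Y)-\phi_j(B^{-1/2}U)|\le1/n$$

under both models. We have obtained a function of $(B,U)$ whose mean tends to zero under (4.1) and to one under (4.2). This contradicts contiguity.

*Class E.* Choose $\vartheta$ with $\theta_0(1-c)^2<\vartheta<c/(1-c)$. Let

$$Y^\circ=G(I-vv')+(X+sGv)v',\qquad s=(1-\sigma^2)^{1/2},$$

be the data from (4.2) with $b\equiv1$, and with $\vartheta$ in place of $\theta_0$. Let $\Theta$ be the projection onto the column space of $G(I-vv')$, and define

$$Y=Y^\circ-s\,\Theta Gv\,e_p'/v_p.$$

Under (A.17), $v_p\ne0$ almost surely.

Fix $v$. The noise matrix $Y-Xv'$ is a function of $G$ which is equivariant under permutations and sign changes of the rows. Its rows are therefore exchangeable, uncorrelated and independent of $X$.

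Every linear combination of its columns has the form

$$G(I-vv')a+a_1(I-\Theta)Gv+a_2\Theta Gv,\qquad a_1=s\,v'a.$$

The variance of one entry is $\|(I-vv')a\|^2+a_1^2(n-p+1)/n+a_2^2(p-1)/n$. This is positive for $a\ne0$. When it is at most one, the mean square of the entries has variance $O(1/n)$.

Moreover,

$$v'\Sigma_y^{-1}v\ge\frac1{\operatorname{Var}(v'y_t)}=\frac1{\sigma^2+s^2(n-p+1)/n}\ge1.$$

After rescaling the factor, (C1) and (C2) thus hold uniformly in $n$ and $v$. Also $\theta=\vartheta(v'\Sigma_y^{-1}v)^2\ge\theta_0$ for large $k_0$ and $n$.

Finally, $s\Theta Gv=Y^\circ\gamma$ for a vector $\gamma$ orthogonal to $v$. Hence

$$Y=Y^\circ(I-\gamma e_p'/v_p).$$

The last matrix is upper triangular. It is almost surely nonsingular, because $\gamma_p$ is a nondegenerate Gaussian variable given $v$ and $G(I-vv')$. By (A.20), $\phi_j(Y)$ can again be approximated by $\phi_j(U)$, where $U$ is the frame of $Y^\circ$. As $\vartheta<\theta_{\rm G}(c)$, we reach the same contradiction.

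*The case $c\ge1$.* Choose $c'<1$ with $\theta_{\rm G}(c')>\theta_0$. Use the Gaussian construction in dimension $\lfloor c'n\rfloor$, and append independent $N(0,1)$ coordinates. These models belong to all three classes, and the added coordinates carry no information. $\square$
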